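\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Lt}{L^2_{\mathrm{tan}}(\Gamma)}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Co}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{Rk}{Remark}

\begin{document}

\title[Boundary stabilization of the 3-D Euler equations]{Boundary feedback stabilization of the three-dimensional incompressible Euler equations}
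\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations in a smooth bounded domain of $\R^3$, controlled on an open part of the boundary that meets every boundary component. We construct a feedback law for the normal velocity and the incoming vorticity which involves only the present velocity in the domain and one scalar phase. For all initial data in $H^3$, without smallness or compatibility conditions, the closed-loop system has solutions, and all of them are global and tend to rest in $H^3$. The main tool is a dynamic boundary condition for the vorticity, which preserves $H^3$ regularity whatever the shape of the inflow set. When there is an admissible potential flow without stagnation points, the phase is not needed, and this flow can itself be made globally exponentially stable.
\end{abstract}

\maketitle

\section{Introduction}

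A quantity carried by a flow can be removed from a bounded region by letting the flow sweep the region while nothing new comes in. For the equation $\partial_tq+\lambda\partial_xq=0$ on $(0,1)$, with $\lambda>0$, this means imposing $q(t,0)=0$. Unless $q(0,0)=0$, this creates a discontinuity, which is a serious matter when $\lambda$ depends on the solution. Perrollaz and Rosier \cite{PR} let the boundary value start from $q(0,0)$ and follow the equation
\be\label{PR1}
\frac{d}{dt}q(t,0)=-K\,\mathrm{sgn}(q(t,0))\,|q(t,0)|^\gamma ,\qquad K>0,\quad 0<\gamma<1,
\ee
which is finite-time stable in the sense of \cite{BB}. In this way they stabilized diagonal $2\times2$ quasilinear systems in finite time, on an interval and on trees. (See \cite{CN} for larger systems.) Observe that the transport equation turns \eqref{PR1} into a condition on the normal derivative:
\be\label{PR2}
K\,\mathrm{sgn}(q)\,|q|^\gamma-\lambda\,\partial_xq=0\qquad\text{at }x=0 .
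\ee

Our purpose is to apply this idea to the Euler equations
\be\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0\qquad\text{in }\Omega,
\ee
where $\Omega\subset\R^3$ is a bounded connected open set with $C^\infty$ boundary $\Gamma$ and outward normal $n$. The fluid may cross the boundary only through a given open set $\Sigma\subset\Gamma$, so that $u\cdot n=0$ on $\Gamma\setminus\Sigma$. The controls are the normal velocity on $\Sigma$ and the data for the vorticity $\omega=\curl u$ on the \emph{inflow set} $\{u\cdot n<0\}$.

This system is exactly controllable when $\Sigma$ meets every component of $\Gamma$, as was proved by Coron \cite{C96} in dimension two and by Glass \cite{G00} in dimension three. The corresponding stabilization problem asks for controls in feedback form that make the rest state globally asymptotically stable. In dimension two it was solved by Coron \cite{C99} for simply connected domains and by Glass \cite{G05} for multiply connected ones. (See also \cite{Ner} for an infinite strip.) As far as we know, no such boundary feedback has been found in dimension three, even for a ball with $\Sigma=\Gamma$.

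There are two obstacles. First, the planar proofs only need a continuous vorticity, whereas vortex stretching requires more regularity, and this regularity is threatened at the edge of the inflow set. The theory of strong solutions in \cite{AKM,GKM} assumes that the inflow set is a union of components of $\Gamma$. This is impossible when $\Gamma$ is connected, since $\int_\Gamma u\cdot n=0$. The restriction disappears for analytic solutions, which are determined by $u\cdot n$ alone \cite{KOS}, but that theory does not extend to Gevrey classes \cite{KOX}. The stability results of \cite{GW} concern perturbations of flows in square or circular pipes. Second, the constraint $\dv\omega=0$ prevents us from damping each component of the incoming vorticity separately. In controllability proofs both obstacles are avoided by extending the flow beyond $\Omega$. The controls then depend on a fictitious exterior flow, and are no longer functions of the state in $\Omega$.

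We overcome both obstacles with a three-dimensional counterpart of \eqref{PR2}. Let $r$ be the distance to $\Gamma$ and let $\Lambda=(1+\Delta_\Gamma)^{1/2}$, where $\Delta_\Gamma=d\delta+\delta d$ is the Hodge Laplacian of $\Gamma$. Near $\Gamma$, the tangential and normal parts of $\omega$ are described by a $1$-form $\eta$ and a $2$-form $\beta$ on $\Gamma$, both depending on $r$. On the inflow set we prescribe
\be\label{defT}
\cT\omega:=(\Lambda-\partial_r)\big((2\Lambda-\partial_r)\eta-\delta\beta\big).
\ee
Formally, the vorticity equation converts $-\partial_r$ into $|u\cdot n|^{-1}\partial_t$ plus tangential terms, so this is a damped evolution law for the boundary values, like \eqref{PR1}. In the form \eqref{defT}, however, it does not degenerate where $u\cdot n$ vanishes. Our first result (Theorem \ref{thm1}) is that, for a given transporting field, this condition leads to a well-posed problem in $H^3$, with no assumption on the inflow set and no compatibility condition.

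Let now $w=Pu$, where $P$ is the Leray projector. Our feedback law is
\be\label{law0}
\begin{gathered}
u\cdot n=M\|w\|_{H^3}\,g(s)+z\ \text{ on }\Gamma,\qquad \cT\omega=F(s)w\ \text{ on the inflow set},\\
\frac{ds}{dt}=M\|w\|_{H^3},\qquad
\frac{dz}{dt}=-K\big(\|w\|_{H^3}+\|z\|\big)^{2-\gamma}\frac{z}{\|z\|^{1-\gamma}} .
\end{gathered}
\ee
The function $g(s)$ vanishes outside $\Sigma$, the operator $F(s)$ has finite rank, and both are smooth and periodic in the scalar phase $s$. The term $z$, measured in $H^{5/2}(\Gamma)$, is the gap between the actual and the desired normal velocity, and it obeys a version of \eqref{PR1}. Our main result (Theorem \ref{thm2}) states that if $\Sigma$ meets every component of $\Gamma$, then $g$, $F$ and $M$ can be chosen so that solutions exist for all data in $H^3$, and all solutions are global and satisfy
\be\label{decay0}
\|u(t)\|_{H^3}\le C\min\big(\|u(0)\|_{H^3},\,1/t\big).
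\ee
The condition on $\Sigma$ is necessary. If some potential flow tangent to $\Gamma\setminus\Sigma$ has no stagnation point, then $g$ and $F$ do not depend on $s$, so that the feedback is stationary, and this flow can also be made globally exponentially stable (Theorem \ref{thm3}). This covers straight ducts, and all domains when $\Sigma=\Gamma$. We do not prove that the solution of the nonlinear closed-loop system is unique, nor that the phase can be dispensed with for every $\Sigma$.

Several other ingredients are borrowed. A potential flow with an amplitude proportional to the size of the vorticity was used in \cite{C99}, where the incoming vorticity already obeys a differential equation in time. The factors in \eqref{defT} are order-reducing operators, familiar from elliptic theory \cite{Eskin}. The linear analysis uses an escape function \cite{DH}, a quasi-compactness argument \cite{Hen}, the splitting off of unstable modes \cite{Tri}, and a weighted Gramian \cite{Sle,Kom}.

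Section \ref{sec2} collects what we need on transport equations. Section \ref{sec3} is devoted to the operator $\cT$ and to the linear problem. In Section \ref{sec4} we construct $F$. The main result is proved in Section \ref{sec5}, and stationary feedback laws are derived in Section \ref{sec6}.

\section{Background on transport equations with an arbitrary inflow set}\label{sec2}

\subsection{Notations}
We write $\|\cdot\|_k$ for the norm of $H^k(\Omega)$ and $|\cdot|_\Gamma$ for that of $L^2(\Gamma)$, for scalar and vector functions alike. $\Lt$ is the space of square integrable tangent fields on $\Gamma$, which we identify with $1$-forms. The projector $P$ is bounded on each $H^k(\Omega)$, vanishes on gradients, and satisfies $\curl P=\curl$. We set
\[
X:=\{w\in H^3(\Omega)^3;\ \dv w=0,\ w\cdot n=0\text{ on }\Gamma\}.
\]
A field $w\in H^2(\Omega)^3$ with $w=Pw$ and $\curl w\in H^2(\Omega)^3$ belongs to $X$, and for every $\varepsilon>0$
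\be\label{divcurl}
\|w\|_3\le C(\|\curl w\|_2+\|w\|_0),\qquad \|w\|_2\le\varepsilon\|w\|_3+C_\varepsilon\|w\|_0
\ee
(see e.g. \cite{BoBr}). We shall often use that $H^3(\Omega)\subset C^{1,1/2}(\Ob)$, and that multiplication is continuous from $H^2\times H^k$ to $H^k$ for $k=0,1,2$, and from $H^1\times H^1$ to $L^2$.

\subsection{The flow}
Let $I=[t_0,t_1]$. A field $U$ is \emph{admissible} if $U\in L^\infty(I;H^3(\Omega)^3)$ and $\dv U=0$ in $\Omega$. Nothing is assumed about the sign of $U\cdot n$. We set $D_U:=\partial_t+U\cdot\nabla$. We extend $U$ to $\R^3$ by a fixed bounded linear extension operator, and denote by $\Phi(t,\tau,x)$ the position at time $t$ of the particle located at $x$ at time $\tau$. The map $\Phi$ is Lipschitz continuous, and of class $C^1$ in $x$. The curves $t\mapsto\Phi(t,t_0,\xi)$ are called \emph{paths}, and ``almost every path'' refers to the Lebesgue measure in $\xi$.

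At each Lebesgue point $t$ of $U:I\to H^3$, all the paths are differentiable with velocity $U(t,\cdot)$, and $\partial_t\Phi(t_0,t,x)=-\nabla_x\Phi(t_0,t,x)U(t,x)$. Hence the Lipschitz map $(t,x)\mapsto\Phi(t_0,t,x)$, from $I\times\Gamma$ to $\R^3$, has Jacobian $|U\cdot n|\,J$, where $J=\det\nabla_x\Phi(t_0,t,x)$. The area formula gives, for every Borel function $h\ge0$,
\be\label{area}
\int_{\R^3}\ \sum_{t:\ \Phi(t,t_0,\xi)\in\Gamma}h\big(t,\Phi(t,t_0,\xi)\big)\,d\xi=\int_I\!\int_\Gamma h\,|U\cdot n|\,J .
\ee
Take first $h=1$, and then the indicator of the set where $U\cdot n=0$ or $t$ is not a Lebesgue point. We find that \emph{almost every path meets $\Gamma$ finitely many times, and crosses it each time}. It enters $\Omega$ at points where $U\cdot n<0$.

\subsection{The initial boundary-value problem}
Let $q\in L^\infty(I;L^2(\Omega))$ satisfy $D_Uq=f\in L^2(I\times\Omega)$ in the sense of distributions. The change to Lagrangian variables is bi-Lipschitz. Hence, after modification on a null set, $q$ is absolutely continuous with derivative $f$ along almost every path, on each of the intervals that this path spends in $\Omega$. In particular it has limits at the ends of these intervals.

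\begin{defi}\label{def1}
We say that $q$ has the \emph{inflow value} $b\in L^2(I\times\Gamma)$ if, for almost every path and each point $(t,x)$ at which this path enters $\Omega$, the limit of $q$ along the path is $b(t,x)$.
\end{defi}

By \eqref{area}, this does not depend on the representative of $b$. For $\tau\le t$ and $x\in\Omega$, let $\cS(t,\tau)h(x):=h(\Phi(\tau,t,x))$ if the path through $(t,x)$ lies in $\Omega$ during $[\tau,t]$, and $\cS(t,\tau)h(x):=0$ otherwise. Let $\cB(t)b(x)$ be the value of $b$ at the last point before time $t$ where this path meets $\Gamma$, and $0$ if there is no such point. Since the flow preserves volume in $\Omega$, the operator $\cS(t,\tau)$ has norm at most $1$ in $L^2(\Omega)$. The following facts are essentially classical \cite{Bar,Boy}.

\begin{prop}\label{transport}
Let $U$ be admissible.
\begin{enumerate}
\item[(i)] Given $q_0\in L^2(\Omega)$, $f\in L^2(I\times\Omega)$ and $b\in L^2(I\times\Gamma)$, the only solution of $D_Uq=f$ in $L^\infty(I;L^2(\Omega))$ with initial value $q_0$ and inflow value $b$ is
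\be\label{duhamel}
q(t)=\cS(t,t_0)q_0+\int_{t_0}^t\cS(t,\tau)f(\tau)\,d\tau+\cB(t)b .
\ee
It belongs to $C(I;L^2(\Omega))$, and for $t'\le t$
\be\label{energy}
\|q(t)\|_0^2\le\|q(t')\|_0^2+2\int_{t'}^t\!\int_\Omega q\cdot f+\int_{t'}^t\!\int_\Gamma|U\cdot n|\,|b|^2 .
\ee
\item[(ii)] A function of $H^1(I\times\Omega)$ has its usual trace as inflow value.
\item[(iii)] Let $U_j$ be admissible fields tending to $U$ weakly-$*$ in $L^\infty(I;H^3)$, and let $t_j\to t$, $\tau_j\to\tau$ with $\tau_j\le t_j$. Then $\cS_j(t_j,\tau_j)$, $\cS_j(t_j,\tau_j)^*$ and $\cB_j(t_j)$ converge strongly to $\cS(t,\tau)$, $\cS(t,\tau)^*$ and $\cB(t)$.
\end{enumerate}
\end{prop}

\begin{proof}
Integration along the paths shows that any solution is given by \eqref{duhamel}, and conversely. Along almost every path, $J$ is constant on each interval spent in $\Omega$. The function $J^{-1}|q|^2\mathbf 1_\Omega$ has derivative $2J^{-1}q\cdot f$ on these intervals, jumps by $J^{-1}|b|^2$ at each entry, and does not increase at exits. Integrating in $\xi$ and using \eqref{area}, we get \eqref{energy}.

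Let us prove (iii). The operators are uniformly bounded by \eqref{energy}, so it is enough to apply them to continuous functions. By the Ascoli theorem and the uniqueness of the paths of $U$, the path of $U_j$ through $(t_j,x)$ converges uniformly to the path of $U$ through $(t,x)$. For almost every $x\in\Omega$, the latter is not on $\Gamma$ at times $t_0$ and $\tau$, meets $\Gamma$ finitely often, and crosses it each time. During $[\tau,t]$ it therefore either stays in $\Omega$ or visits $\R^3\setminus\Ob$, and the same alternative holds for the path of $U_j$ during $[\tau_j,t_j]$ when $j$ is large. For the same reason, the last points on $\Gamma$ converge. The claims for $\cS_j$ and $\cB_j$ follow by dominated convergence. The adjoint $\cS^*$ is defined like $\cS$ with time reversed, and is treated in the same way.

Taking $U_j=U$ in (iii) gives the continuity in (i). Finally, (ii) is clear for smooth functions, and extends by density through \eqref{duhamel}.
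\end{proof}

\section{A boundary condition for the incoming vorticity}\label{sec3}

\subsection{Definition of the boundary operator}
Fix $r_0>0$ such that $(x',r)\mapsto x'-rn(x')$ defines smooth coordinates $\Gamma\times[0,5r_0]$ on the collar $\{r\le5r_0\}$. We extend $n$ to the collar independently of $r$, and denote by $\Pi$ the orthogonal projection onto $n^\perp$. Given a vector field $\omega$, we write
\[
\omega_1\,dx_2\wedge dx_3+\omega_2\,dx_3\wedge dx_1+\omega_3\,dx_1\wedge dx_2=\beta+dr\wedge\eta ,
\]
where $\beta(r)$ is a $2$-form and $\eta(r)$ a $1$-form on $\Gamma$. From now on $d$ is the exterior derivative on $\Gamma$ and $\delta$ is its adjoint. The form $\partial_r\beta-d\eta$ is the product of $\dv\omega$ by a smooth nonvanishing $2$-form. The operator $\Lambda=(1+\Delta_\Gamma)^{1/2}$ commutes with $d$, $\delta$ and $\partial_r$, and it is a pseudodifferential operator of order one on $\Gamma$ \cite{See}.

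Formula \eqref{defT} defines $\cT\omega$ in the whole collar. We regard it as an $\R^3$-valued field which is \emph{tangent}, that is, orthogonal to $n$. Expanding the product, we get
\be\label{Tsplit}
\cT=\cT_2+\Lambda\cT_1,\qquad \cT_2\omega=(2\Lambda^2+\partial_r^2)\eta+\partial_r\delta\beta,\qquad \cT_1\omega=-3\partial_r\eta-\delta\beta ,
\ee
where $\cT_k$ is a differential operator of order $k$ with smooth coefficients. Fix a smooth function $\chi=\chi(r)$, equal to $1$ for $r\le2r_0$ and to $0$ for $r\ge3r_0$, and set
\[
\cQ\omega:=\big(\chi\,\cT\omega,\ (1-\chi)\nabla^2\omega\big).
\]

\begin{lem}\label{elliptic}
{\rm (i)} For all $\omega\in H^2(\Omega)^3$,
\be\label{ell}
\|\omega\|_2\le C\big(\|\cQ\omega\|_0+\|\dv\omega\|_1+\|\omega\|_1\big).
\ee
{\rm (ii)} Let $\omega\in H^1(\Omega)^3$ be divergence free and vanish for $r\ge4r_0$, and let $r_1\ge0$. If $\cT\omega=0$ for $r>r_1$, then $\omega=0$ for $r>r_1$.

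\noindent{\rm (iii)} $\cT$ is an isomorphism from the divergence free $H^2$ fields vanishing for $r\ge4r_0$ onto the tangent $L^2$ fields vanishing for $r\ge4r_0$.
\end{lem}

\begin{proof}
(i) For a form $h\in H^1(\Gamma\times\R^+)$ and $c\in\{1,2\}$, an integration by parts gives
\[
\|(c\Lambda-\partial_r)h\|_{L^2}^2=c^2\|\Lambda h\|_{L^2}^2+\|\partial_rh\|_{L^2}^2+c\,|\Lambda^{1/2}h(0)|_\Gamma^2 .
\]
Applying this also to $\Lambda h$ and $\partial_rh$, we obtain
\be\label{order}
\|h\|_{H^{k+1}}\le C\|(c\Lambda-\partial_r)h\|_{H^k},\qquad h\in H^{k+1}(\Gamma\times\R^+),\quad k=0,1 .
\ee
Assume first that $\omega$ vanishes for $r\ge4r_0$. Put $\zeta=(2\Lambda-\partial_r)\eta-\delta\beta$ and $h=\partial_r\beta-d\eta$. By \eqref{order}, $\|\zeta\|_{H^1}\le C\|\cT\omega\|_0$. Since $\Gamma$ is a surface, $d\delta\beta=\Delta_\Gamma\beta$, and so $d\zeta=(2\Lambda-\partial_r)(\partial_r\beta-h)-\Delta_\Gamma\beta$. Thus
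\[
(\Lambda-\partial_r)^2\beta=\beta-d\zeta-(2\Lambda-\partial_r)h,\qquad (2\Lambda-\partial_r)\eta=\zeta+\delta\beta .
\]
Estimating $\beta$ and then $\eta$ by \eqref{order}, we find
\be\label{ell2}
\|\omega\|_2\le C\big(\|\cT\omega\|_0+\|\dv\omega\|_1+\|\omega\|_0\big).
\ee
For a general $\omega$, we apply \eqref{ell2} to $\chi\omega$ and estimate $(1-\chi)\omega$ directly. The terms containing derivatives of $\chi$ are bounded by $C\|\omega\|_1$, and \eqref{ell} follows.

(ii) The equations $\cT\omega=q$, $\dv\omega=0$ read
\be\label{ode}
\partial_r\zeta=\Lambda\zeta-q,\qquad \partial_r\eta=2\Lambda\eta-\delta\beta-\zeta,\qquad \partial_r\beta=d\eta .
\ee
On each eigenspace of $\Delta_\Gamma$, this is a finite system of linear differential equations in $r$. Its solution vanishes for $r>4r_0$, hence for $r>r_1$.

(iii) By (ii), \eqref{ell2} and the Rellich theorem, $\cT$ is injective with closed range. If $q$ involves finitely many eigenspaces, we obtain a preimage in $H^2$ by solving \eqref{ode} with zero data at $r=4r_0$. So the range is also dense.
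\end{proof}

By \eqref{divcurl} and \eqref{ell}, an equivalent norm on $X$ is given by
\[
\|w\|_X^2:=\|\cQ\curl w\|_0^2+\|w\|_0^2 .
\]
The second property of $\cT$ is that it almost commutes with the vorticity equation. Set
\[
R(U,\omega):=U\cdot\nabla(\cQ\omega)-\cQ(U\cdot\nabla\omega-\omega\cdot\nabla U),
\]
and define $R_\cT(U,\omega)$ in the collar in the same way, with $\cT$ in place of $\cQ$.

\begin{lem}\label{commute}
$R$ and $R_\cT$ are bounded bilinear maps from $H^3\times H^2$ to $L^2$. If $\rho\in C^\infty(\Ob)$, the commutator $[\cQ,\rho]$ is bounded from $H^{k+1}$ to $H^k$ for $k=0,1$.
\end{lem}

\begin{proof}
We may replace $\Lambda$ in \eqref{Tsplit} by $\Lambda\Pi$, a matrix of pseudodifferential operators of order one. The term $\cT(\omega\cdot\nabla U)$ is bounded because $H^2$ is an algebra. Next,
\[
[U\cdot\nabla,\cT]=[U\cdot\nabla,\cT_2]+\Lambda[U\cdot\nabla,\cT_1]+[U\cdot\nabla,\Lambda]\cT_1 .
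\]
By the Leibniz rule and the product estimates, $[U\cdot\nabla,\cT_k]$ maps $H^2$ to $H^{2-k}$ with norm at most $C\|U\|_3$. Write $U\cdot\nabla=f_0\partial_r+\sum_{i=1}^3f_iY_i$, where the $Y_i$ are fixed smooth vector fields on $\Gamma$ and $\|f_i\|_{C^1}\le C\|U\|_3$. Then
\[
[U\cdot\nabla,\Lambda]=[f_0,\Lambda]\partial_r+\sum_{i=1}^3\big([f_i,\Lambda]Y_i+f_i[Y_i,\Lambda]\big).
\]
The operators $[Y_i,\Lambda]$ are of order one. By the theorem of Calder\'on and Coifman--Meyer \cite{CM}, the commutator of a pseudodifferential operator of order one with a Lipschitz function $f$ is bounded on $L^2$, with norm at most $C\|f\|_{W^{1,\infty}}$. Using this for each $r$, we see that $[U\cdot\nabla,\Lambda]$ maps $H^1$ to $L^2$ with norm at most $C\|U\|_3$. This proves the claim for $R_\cT$. The additional terms in $R$ are handled by the Leibniz rule.

The last assertion follows from the same decomposition, since $[\Lambda,\rho]$ is an operator of order zero on $\Gamma$ depending smoothly on $r$.
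\end{proof}

\subsection{The linear problem}
Let $U$ be admissible and $b\in L^2(I;\Lt)$. We consider the problem
\be\label{lin}
\partial_tw+P(\omega\times U)=0,\qquad \omega=\curl w,\qquad \cT\omega=b\ \text{ on the inflow set}.
\ee
If $w\in L^\infty(I;X)$ satisfies the first equation, then $\partial_tw\in L^\infty(I;H^2)$, so that $w$ is weakly continuous in $X$. Moreover
\be\label{vort}
D_U\omega=\omega\cdot\nabla U,\qquad\text{whence}\qquad D_U(\cQ\omega)=R(U,\omega)\in L^\infty(I;L^2).
\ee
We call $w$ a \emph{solution} of \eqref{lin} if, in addition, $\chi\cT\omega$ has the inflow value $b$ in the sense of Definition \ref{def1}. Then $\cQ\omega$ has the inflow value $(b,0)$, which we also denote by $b$.

\begin{thm}\label{thm1}
For every admissible $U$, every $b\in L^2(I;\Lt)$ and every $w_0\in X$, problem \eqref{lin} has a unique solution with $w(t_0)=w_0$. It belongs to $C(I;X)$, and for $t'\le t$
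\be\label{linest}
\|w(t)\|_X^2\le\|w(t')\|_X^2+C\int_{t'}^t\|U\|_3\big(\|w\|_X^2+|b|_\Gamma^2\big)\,d\tau ,
\ee
where $C$ depends only on $\Omega$.
\end{thm}

\begin{proof}
The continuity and \eqref{linest} follow from Proposition \ref{transport} applied to $\cQ\omega$, from Lemma \ref{commute}, and from $\frac d{dt}\|w\|_0^2\le C\|U\|_3\|w\|_1^2$. Uniqueness follows by Gronwall's lemma.

Let $m=\|U\|_{L^\infty}$. It is enough to prove existence when $m(t_1-t_0)\le r_0$, and to iterate. We look for the vorticity in the form $\omega^1+\omega^2$, with initial values $\curl(\chi w_0)$ and $\curl((1-\chi)w_0)$.

Let $\omega^2\in L^\infty(I;H^2)$ be the solution of the linear Cauchy problem $D_U\omega^2=\omega^2\cdot\nabla U$ in $\R^3$. Its support stays in $\Omega\cap\{r\ge r_0\}$. Its divergence is transported by the flow, and thus vanishes.

To construct $\omega^1$, we solve
\be\label{eqq}
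D_Uq=\Pi R_\cT(U,\cT^{-1}\Pi q)-\big(q\cdot(U\cdot\nabla n)\big)\,n,\qquad q(t_0)=\cT\curl(\chi w_0),
\ee
with inflow value $b$, among the $q\in C(I;L^2(\Omega)^3)$ such that $q(t)=0$ for $r>3r_0+m(t-t_0)$. By Lemmas \ref{elliptic} and \ref{commute}, the right-hand side is a bounded linear function of $q(t)$ in $L^2$, and it has the same support property. Formula \eqref{duhamel} also preserves this property, because $r$ varies at speed at most $m$ along the paths. Hence the Picard iterations converge to a solution.

Equation \eqref{eqq} gives $D_U(q\cdot n)=0$, with zero initial and inflow values, so $q$ is tangent. Let $\omega^1=\cT^{-1}q$. The tangential part of \eqref{eqq} is
\[
\partial_tq+\cT(U\cdot\nabla\omega^1-\omega^1\cdot\nabla U)=0 .
\]
Therefore $\cT$ annihilates the field $\omega^1(t)-\omega^1(t_0)+\int_{t_0}^t\curl(\omega^1\times U)$. This field is in $H^1$, is divergence free, and vanishes for $r\ge4r_0$. By Lemma \ref{elliptic}(ii), it is zero.

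Thus $\omega=\omega^1+\omega^2\in L^\infty(I;H^2)$ solves $\partial_t\omega+\curl(\omega\times U)=0$, and $\cT\omega=q$ for $r<r_0$. The field $w(t)=w_0-\int_{t_0}^tP(\omega\times U)$ satisfies $\curl w=\omega$. By \eqref{divcurl} it lies in $L^\infty(I;X)$, and it solves \eqref{lin}.
\end{proof}

\begin{lem}\label{closed}
Let $w_j$ be solutions of \eqref{lin} with data $(U_j,b_j)$. Assume that $(w_j)$ is bounded in $L^\infty(I;X)$ and that $U_j\to U$ weakly-$*$ in $L^\infty(I;H^3)$. Then a subsequence converges to some $w$ in $C(I;H^2)$, and weakly in $X$ at each time. If $b_j\to b$ in $L^2(I\times\Gamma)$ along this subsequence, then $w$ solves \eqref{lin} with data $(U,b)$.
\end{lem}

\begin{proof}
Since $\partial_tw_j$ is bounded in $L^\infty(I;H^2)$, the Ascoli theorem gives the subsequence, and the first equation of \eqref{lin} passes to the limit. We may assume that $R(U_j,\omega_j)$ converges weakly in $L^2(I\times\Omega)$ to some $f$. By Proposition \ref{transport}(iii) for $\cS_j^*$ and $\cB_j$, formula \eqref{duhamel} for $\cQ\omega_j$ passes to the weak limit. Hence $\cQ\omega$ is given by \eqref{duhamel}, and has the inflow value $b$.
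\end{proof}

\section{Stabilization of the linear problem along a potential flow}\label{sec4}

In this section the time variable is denoted by $s$.

\begin{defi}
A \emph{sweeping flow} is a field $y=\nabla\theta$, where $\theta\in C^\infty(\R\times\Ob)$ is $1$-periodic in $s$ and harmonic in $x$, with the following two properties. The function $g:=y\cdot n$ vanishes on $\Gamma\setminus\Sigma$. For some integer $L$, no solution of $dx/ds=y(s,x)$ stays in $\Ob$ during a closed time interval of length $L$.
\end{defi}

Such flows are the basis of the controllability results of \cite{C96,G00}. A proof of the next statement, which is due to these works, is included in the appendix.

\begin{prop}\label{sweep}
If $\Sigma$ meets every component of $\Gamma$, there exists a sweeping flow.
\end{prop}

We fix a sweeping flow $y$, and extend it to a smooth periodic field with compact support in $x\in\R^3$. We call \emph{gain} a family of operators of the form
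\[
F(s)w=\sum_{i=1}^\ell\Big(\int_\Omega w\cdot f_i(s,x)\,dx\Big)b_i ,
\]
where the $f_i\in C^\infty(\R\times\Ob)^3$ are $1$-periodic in $s$ and the $b_i$ are smooth tangent fields on $\Gamma$. The rest of this section is the proof of the following result.

\begin{prop}\label{linstab}
There exist a gain $F$ and positive numbers $\varepsilon,\sigma,C$ with the following property. If $U$ is admissible on an interval $I$ and $\|U-y\|_{L^\infty(I;H^3)}\le\varepsilon$, then every solution of \eqref{lin} with $b(s)=F(s)w(s)$ satisfies
\be\label{expdec}
\|w(s)\|_3\le Ce^{-\sigma(s-s')}\|w(s')\|_3,\qquad s',s\in I,\quad s'\le s .
\ee
If $y$ does not depend on $s$, then $F$ can be chosen independent of $s$.
\end{prop}

\subsection{Damping of the high frequencies}

\begin{lem}\label{HF}
There exist $\varepsilon_0,C>0$ such that, if $\|U-y\|_{L^\infty(0,S;H^3)}\le\varepsilon_0$ for some $S>0$, every solution of \eqref{lin} on $[0,S]$ satisfies
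\be\label{hf}
\|w(S)\|_3^2\le Ce^{-2S}\|w(0)\|_3^2+C\int_0^Se^{-2(S-s)}\big(\|w\|_0^2+|b|_\Gamma^2\big)\,ds .
\ee
\end{lem}

\begin{proof}
We first construct a smooth periodic function $\varphi$ such that $D_y\varphi=1$ on $\mathcal K=(\R/\Z)\times\Ob$. Let $\Psi_t$ be the flow of the vector field $D_y$ on $(\R/\Z)\times\R^3$. The compact set $\mathcal K$ is covered by finitely many open sets $O_l$ such that $\Psi_{t_l}(O_l)\cap\mathcal K=\emptyset$ for some $t_l>0$. Choose $\psi_l\in C_0^\infty(O_l)$ with $\sum\psi_l=1$ on $\mathcal K$, and let $\varphi=\sum_l\int_0^{t_l}\psi_l\circ\Psi_{-t}\,dt$. Then $D_y\varphi=\sum_l(\psi_l-\psi_l\circ\Psi_{-t_l})$, which equals $1$ on $\mathcal K$.

Let $\lambda\ge1$, $\rho=e^{-\lambda\varphi}$ and $\varpi=\rho\,\omega$. Assume that $V=U-y$ satisfies $\|V\|_3\le1/\lambda$. By \eqref{vort}, $D_U\varpi-\varpi\cdot\nabla U=-\lambda(1+V\cdot\nabla\varphi)\varpi$, so that
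\[
D_U(\cQ\varpi)=-\lambda\cQ\varpi+f,\qquad f=R(U,\varpi)-\lambda\cQ\big((V\cdot\nabla\varphi)\varpi\big).
\]
By Lemma \ref{commute}, $\|f\|_0\le C\|\varpi\|_2$ with $C$ independent of $\lambda$. Since $\dv\varpi=\nabla\rho\cdot\omega$, \eqref{ell} yields
\[
\|f\|_0\le C_0\|\cQ\varpi\|_0+C_\lambda\|\omega\|_1 ,
\]
where $C_0$ does not depend on $\lambda$. We fix $\lambda=C_0+2$ and $\varepsilon_0=1/\lambda$.

Write $\cQ\varpi=\rho\,\cQ\omega+h$, with $h=[\cQ,\rho]\omega$. As $\partial_s\omega\in L^\infty(0,S;H^1)$, Lemma \ref{commute} shows that $h\in H^1((0,S)\times\Omega)$. By Proposition \ref{transport}(ii), $\cQ\varpi$ has the inflow value $\rho b+h|_\Gamma$, and
\[
|h|_\Gamma^2\le C\|h\|_0\|h\|_1\le C\|\omega\|_1\|\omega\|_2 .
\]
The continuous function $E=\|\cQ\varpi\|_0^2+\|w\|_0^2$ is comparable to $\|w\|_3^2$, by \eqref{divcurl} and \eqref{ell}. Using \eqref{energy} and then \eqref{divcurl}, we obtain in the sense of distributions
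\[
E'\le-4E+C\|w\|_2\|w\|_3+C|b|_\Gamma^2\le-2E+C\big(\|w\|_0^2+|b|_\Gamma^2\big),
\]
and \eqref{hf} follows.
\end{proof}

\subsection{The unstable modes}
In this subsection $U=y$.

\begin{lem}\label{null}
For every smooth $w_0\in X$, there is a $b$ such that the solution of \eqref{lin} with $w(0)=w_0$ satisfies $w(L)=0$.
\end{lem}

\begin{proof}
By a partition of unity, $w_0$ is the restriction to $\Ob$ of a finite sum of fields $v_l\in C_0^\infty(\R^3)^3$, where the flow of $y$ starting at time $0$ carries the support of $v_l$ outside $\Ob$ during some open interval $I_l\subset(0,L)$. Let $v_l(s)$ be obtained by transporting $v_l$ as a $1$-form, so that
\[
\partial_sv_l+\curl v_l\times y+\nabla(y\cdot v_l)=0 .
\]
Let $\kappa_l(s)$ be smooth, equal to $1$ before $I_l$ and to $0$ after $I_l$. Then $v=\sum\kappa_lv_l$ solves the same equation in $\Omega$. The smooth field $w=P(v|_\Omega)$ solves \eqref{lin} with $b=(\cT\curl w)|_\Gamma$, and $w(L)=0$.
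\end{proof}

\begin{lem}\label{rough}
There exist $\sigma_0\in(0,1)$, $C>0$ and a $1$-periodic measurable family of finite rank operators $F_0(s):X\to\Lt$, whose Hilbert--Schmidt norm is in $L^2(0,1)$, such that for all $S>0$ every solution of \eqref{lin} on $[0,S]$ with $U=y$ and $b=F_0w$ satisfies
\be\label{roughdec}
\sup_{0\le s\le S}e^{2\sigma_0s}\|w(s)\|_3^2+\int_0^Se^{2s}|b|_\Gamma^2\,ds\le C\|w(0)\|_3^2 .
\ee
If $y$ does not depend on $s$, then $F_0$ is constant.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to finite dimension.} Let $\cE(s,s')$ be the evolution operator of \eqref{lin} for $U=y$ and $b=0$, and let $\cE=\cE(1,0)$. By periodicity and \eqref{hf},
\[
\|\cE^kw_0\|_3\le Ce^{-k}\|w_0\|_3+C\|\cE(\cdot,0)w_0\|_{L^2((0,k)\times\Omega)} .
\]
Fix $k$ such that $Ce^{-k}\le1/4$. The operator in the last term is compact by Lemma \ref{closed}, so this term is at most $\|w_0\|_3/4$ on a closed subspace of finite codimension. Thus $\cE^k$ is the sum of an operator of norm at most $1/2$ and of an operator of finite rank, and the essential spectral radius of $\cE$ is less than $1$.

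Let $\pi_0$ be the Riesz projector for the part of the spectrum of $\cE$ of modulus at least $1$. Its range $X_+$ has finite dimension, and the spectral radius of $\cE$ on $\ker\pi_0$ is less than $1$. If $X_+=\{0\}$, we take $F_0=0$. Otherwise let $A=\cE|_{X_+}$. It is invertible, and $\|A^{-k}\|$ grows at most polynomially. For $s\ge0$ we set
\[
\pi(s):=A^{-k}\pi_0\,\cE(k,s),
\]
which does not depend on the integer $k\ge s$. This family is locally bounded and strongly right continuous, hence measurable.

If $w$ solves \eqref{lin}, then $\xi(s):=\pi(s)w(s)$ is constant on each interval where $b=0$. When $w(0)=0$, $\xi(k)$ is a bounded linear function of $b\in L^2(0,k;\Lt)$, by \eqref{linest}. We represent it by the Riesz theorem and apply the result to $b\mathbf 1_{(0,s)}$. This gives, for every solution,
\be\label{xi}
\xi(s)=\pi_0w(0)+\int_0^sB(\tau)b(\tau)\,d\tau ,
\ee
where $B(\tau):\Lt\to X_+$ is locally square integrable in $\tau$. Since the problem is invariant under $s\mapsto s+1$,
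\be\label{shift}
\pi(s+1)=A^{-1}\pi(s),\qquad B(s+1)=A^{-1}B(s).
\ee

\emph{Step 2: the feedback.} By \eqref{shift}, the integral
\[
W(s):=\int_s^\infty e^{-2(\tau-s)}B(\tau)B(\tau)^*\,d\tau
\]
converges, and $W(s+1)=A^{-1}W(s)(A^{-1})^*$. Assume that $W(0)\xi_*=0$. Then $B^*\xi_*=0$ almost everywhere. By \eqref{xi} and Lemma \ref{null}, $\xi_*$ is orthogonal to $\pi_0w_0$ for all smooth $w_0\in X$. These fields are dense in $X$, so $\xi_*=0$. Hence $W(k)$ is positive definite for all integers $k\ge0$, and so is $W(s)$, because $W(s)\ge e^{-2(k-s)}W(k)$ for $k\ge s$. We define
\[
F_0(s):=-B(s)^*W(s)^{-1}\pi(s).
\]
This family has the required integrability, and it is $1$-periodic by \eqref{shift}.

Let $b=F_0w=-B^*W^{-1}\xi$ and $G=\langle W^{-1}\xi,\xi\rangle$. From $W'=2W-BB^*$ and $\xi'=Bb$ we get $G'=-2G-|b|_\Gamma^2$, that is,
\[
e^{2s}G(s)+\int_0^se^{2\tau}|b|_\Gamma^2\,d\tau=G(0)\le C\|w(0)\|_3^2 .
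\]
At integer times, $G(k)=\langle W(0)^{-1}\pi_0w(k),\pi_0w(k)\rangle$, so that $\|\pi_0w(k)\|_3\le Ce^{-k}\|w(0)\|_3$. Moreover, by \eqref{linest},
\[
\|w(k+1)-\cE w(k)\|_3\le C\|b\|_{L^2((k,k+1)\times\Gamma)}\le Ce^{-k}\|w(0)\|_3 .
\]
As the spectral radius of $\cE$ on $\ker\pi_0$ is less than $1$, the sequence $(1-\pi_0)w(k)$ also decays exponentially. Using \eqref{linest} between integer times, we obtain \eqref{roughdec}.

\emph{Step 3: the stationary case.} If $y$ does not depend on $s$, the operators $\cE(h,0)$, $h\ge0$, form a semigroup. They commute with $\cE$, hence with $\pi_0$, and their restrictions $A_h$ to $X_+$ are invertible. Then $\pi(s)=A_s^{-1}\pi_0$, and \eqref{shift} holds with $(h,A_h)$ in place of $(1,A)$. It follows that $F_0(\cdot+h)=F_0$ almost everywhere for each $h>0$, so $F_0$ is constant outside a null set.
\end{proof}

\subsection{End of the proof of Proposition \ref{linstab}}
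The functionals $w\mapsto\int_\Omega w\cdot f$, with $f$ smooth, separate the points of the Hilbert space $X$, so they are dense in its dual. Consequently there are gains $F_j$ tending to $F_0$ in $L^2(0,1)$ for the Hilbert--Schmidt norm. We take them constant if $F_0$ is constant.

Let $S$ be a large integer. We claim that for some $j$, every solution on $[0,S]$ with $b=F_jw$ and $\|U-y\|_{L^\infty(0,S;H^3)}\le1/j$ satisfies $\|w(S)\|_3\le\frac12\|w(0)\|_3$.

If not, there are such solutions $w_j$ with $\|w_j(0)\|_3=1$ and $\|w_j(S)\|_3>1/2$. They are bounded in $C([0,S];X)$ by \eqref{linest} and Gronwall's lemma. Let $w$ be a limit given by Lemma \ref{closed}. Since $F_0(s)$ is compact, $F_0(s)w_j(s)\to F_0(s)w(s)$ for each $s$, and so $F_jw_j\to F_0w$ in $L^2((0,S)\times\Gamma)$. Thus $w$ solves \eqref{lin} with $U=y$ and $b=F_0w$, and $\|w(0)\|_3\le1$. We apply \eqref{hf} to $w_j$, let $j\to\infty$, and use \eqref{roughdec}:
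\[
\frac14\le Ce^{-2S}+C\int_0^Se^{-2(S-s)}\big(\|w\|_0^2+|b|_\Gamma^2\big)\,ds\le C'e^{-2\sigma_0S}.
\]
Since $C'$ does not depend on $S$, this is false for $S$ large, and the claim is proved.

We take $F=F_j$ and $\varepsilon=1/j$. By periodicity, the norm of $w$ is at least halved on each interval $[k,k+S]\subset I$ with $k\in\Z$. By \eqref{linest}, it grows at most by a fixed factor on intervals of length at most $S$. This gives \eqref{expdec}. \qed

\section{Global boundary stabilization of the Euler equations}\label{sec5}

\subsection{The closed-loop system}
Let $y$ be a sweeping flow, $g=y\cdot n$, and let $F$ and $\varepsilon$ be given by Proposition \ref{linstab}. We choose any numbers
\[
M\ge\max(1,1/\varepsilon),\qquad K>0,\qquad \gamma\in(0,1),\qquad a_*\ge0 .
\]
The stabilization of the rest state corresponds to $a_*=0$; positive values will be used in Section \ref{sec6}. The space of velocities is
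\[
\mathcal V:=\{u\in H^3(\Omega)^3;\ \dv u=0,\ u\cdot n=0\text{ on }\Gamma\setminus\Sigma\}.
\]
With a state $(u,s)\in\mathcal V\times\R$ we associate
\be\label{vars}
w=Pu,\qquad a=a_*+M\|w\|_3,\qquad z=u\cdot n-a\,g(s),\qquad N=\|w\|_3+\|z\| ,
\ee
where $\|z\|$ is the norm of $H^{5/2}(\Gamma)$. If $\theta_z$ is a harmonic function with normal derivative $z$, then
\be\label{decomp}
u=w+a\,y(s)+\nabla\theta_z,\qquad C^{-1}N\le\|u-a_*y(s)\|_3\le CN .
\ee
The closed-loop system consists of \eqref{euler} and
\be\label{law}
\frac{ds}{dt}=a,\qquad \frac{dz}{dt}=-K(a_*+N)N^{1-\gamma}\frac{z}{\|z\|^{1-\gamma}},\qquad \cT\omega=F(s)w\ \text{ on the inflow set},
\ee
where $z/\|z\|^{1-\gamma}=0$ for $z=0$. For $a_*=0$ this is \eqref{law0}.

For $u\in C([0,T);\mathcal V)$, equation \eqref{euler} holds with some distribution $p$ if and only if $\partial_tw+P(\omega\times u)=0$. Accordingly, a \emph{solution} on $[0,T)$ is a pair $(u,s)\in C([0,T);\mathcal V\times\R)$ such that $s$ and $z$ are $C^1$ solutions of the first two equations in \eqref{law}, and $w$ solves \eqref{lin} with $U=u$ and $b=F(s)w$ on compact subintervals.

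\begin{thm}\label{thm2}
Assume that $\Sigma$ meets every component of $\Gamma$, and let the feedback be chosen as above. For every $(u_0,s_0)\in\mathcal V\times\R$, the system \eqref{euler}, \eqref{law} has a solution starting from $(u_0,s_0)$. Every solution can be extended to $[0,+\infty)$ and satisfies
\be\label{main}
\|u(t)-a_*y(s(t))\|_3\le C\min\Big(e^{-\sigma a_*t}\,\|u_0-a_*y(s_0)\|_3,\ \frac1t\Big),\qquad t>0,
\ee
with constants $C,\sigma>0$ independent of the solution. In particular, for $a_*=0$, estimate \eqref{decay0} holds and the rest state is globally asymptotically stable in $\mathcal V$.
\end{thm}

\begin{Rk}
\begin{enumerate}
\item The assumption on $\Sigma$ is necessary. If $u\cdot n=0$ on a whole component $\Gamma_0$, then $\int_{\Gamma_0}|\omega\cdot n|$ is constant in time, by Kelvin's theorem.
\item No choice of controls allows one to replace $1/t$ by $o(1/t)$ in \eqref{decay0}. Indeed, let $u_0=\nu v$, with $\nu>0$ small and $\curl v(x_0)\ne0$ at some $x_0\in\Omega$. If $\|u(t)\|_3\le C\nu$, the particle starting from $x_0$ is still in $\Omega$ at a time $c/\nu$, and its vorticity is then at least $c'\nu$.
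\end{enumerate}
\end{Rk}

In the proof we shall use that, for a bounded function $c\ge0$, the only solution of $z'=-c(t)z/\|z\|^{1-\gamma}$ with $z(0)=z_0\ne0$ is
\be\label{zexp}
z(t)=\Big(1-(1-\gamma)\|z_0\|^{\gamma-1}\int_0^tc\Big)_+^{1/(1-\gamma)}z_0 ,
\ee
and that $z\equiv0$ if $z_0=0$. In particular $z(t)$ vanishes on $\Gamma\setminus\Sigma$ whenever $z_0$ does.

\subsection{Local existence}
The amplitude $a$ depends on the full $H^3$ norm, so we need approximate solutions that converge strongly in $H^3$. Let $[t]=\lfloor jt\rfloor/j$. We define continuous functions $w_j,s_j,z_j$, with the initial values $w_0,s_0,z_0$ given by \eqref{vars}, successively on the intervals $[k/j,(k+1)/j]$. With $a_j$, $N_j$ and $u_j$ related to them as in \eqref{vars}--\eqref{decomp}, we require that
\[
s_j'(t)=a_j([t]),\qquad z_j'(t)=-K\big((a_*+N_j)N_j^{1-\gamma}\big)([t])\,\frac{z_j(t)}{\|z_j(t)\|^{1-\gamma}},
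\]
and that $w_j$ solve \eqref{lin} with $U_j(t)=u_j([t])$ and $b_j(t)=F(s_j([t]))w_j([t])$. This is possible by Theorem \ref{thm1}.

We have $\|u_j\|_3\le C_1(a_*+\|w_j\|_X+\|z_0\|)$ for some $C_1$. Let $m=C_1(a_*+2\|w_0\|_X+\|z_0\|)$. As long as $\|U_j\|_3\le m$, estimate \eqref{linest} gives $\|w_j(t)\|_X\le e^{C_2mt}\|w_0\|_X$ for some $C_2$. Choose $T>0$ with $e^{C_2mT}\le2$. By induction on $k$, both bounds hold on $[0,T]$.

We now extract a subsequence. By the Ascoli theorem and \eqref{zexp}, we may assume that $w_j\to w$ in $C([0,T];H^2)$, and that $s_j\to s$ and $z_j\to z$ uniformly. We may also assume that $\alpha_j:=a_j([\cdot])$ tends to some $\alpha$ weakly-$*$ in $L^\infty(0,T)$. Then $b_j\to b:=F(s)w$ uniformly, and $U_j$ tends weakly-$*$ to
\[
U:=w+\alpha\,y(s)+\nabla\theta_z .
\]
By Lemma \ref{closed}, $w$ solves \eqref{lin} with data $(U,b)$. In particular $w\in C([0,T];X)$.

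Let $d_j(t)=\sup_{\tau\le t}\|w_j(\tau)-w(\tau)\|_3$, and let $o(1)$ denote quantities tending to $0$ uniformly on $[0,T]$. The continuity of $w$ implies that
\[
U_j-U=(\alpha_j-\alpha)\,y(s)+e_j,\qquad \|e_j(t)\|_3\le d_j(t)+o(1).
\]
By \eqref{vort} and \eqref{duhamel},
\begin{align*}
\cQ(\omega_j-\omega)(t)={}&(\cS_j-\cS)(t,0)\,\cQ\omega(0)+\big(\cB_j(t)b_j-\cB(t)b\big)+\int_0^t(\cS_j-\cS)(t,\tau)R(U,\omega)\,d\tau\\
&+\int_0^t(\alpha_j-\alpha)\,\cS_j(t,\tau)R(y(s),\omega)\,d\tau\\
&+\int_0^t\cS_j(t,\tau)\big(R(e_j,\omega)+R(U_j,\omega_j-\omega)\big)\,d\tau .
\end{align*}
The first four terms are $o(1)$ in $L^2(\Omega)$. To see this, evaluate them along an arbitrary sequence $t_j\to t$. The first three tend to $0$ by Proposition \ref{transport}(iii) and dominated convergence. In the fourth, $\mathbf 1_{\{\tau<t_j\}}\cS_j(t_j,\tau)R(y(s),\omega)$ converges in $L^1(0,T;L^2)$ to some $h$, for the same reason. Moreover $\int_0^T(\alpha_j-\alpha)h\,d\tau\to0$ in $L^2$, as one sees by approximating $h$ by step functions.

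The last term is estimated by Lemma \ref{commute}. Since $\|w_j-w\|_0=o(1)$, we arrive at
\[
d_j(t)\le o(1)+C\int_0^td_j(\tau)\,d\tau .
\]
Hence $w_j\to w$ in $C([0,T];X)$. It follows that $\alpha=a_*+M\|w\|_3$, and that $s$ and $z$ satisfy \eqref{law}. Thus $(U,s)$ is a solution of the closed-loop system on $[0,T]$.

\subsection{Decay of the solutions}
Let $(u,s)$ be any solution, and set $\mu(t)=\int_0^t(a_*+N)$. We shall prove that
\be\label{key}
N(t)\le Ce^{-\sigma(\mu(t)-\mu(t'))}N(t'),\qquad t'\le t .
\ee
By \eqref{decomp}, $\|u\|_3\le C\mu'$. Hence \eqref{linest} gives
\be\label{grow}
\|w(t)\|_3\le Ce^{C(\mu(t)-\mu(t'))}\|w(t')\|_3 .
\ee
Since $\|z\|$ is nonincreasing, it follows that
\be\label{short}
N(t)\le CN(t')\qquad\text{if }t'\le t\text{ and }\mu(t)-\mu(t')\le1 .
\ee
Once $z$ vanishes, it remains zero. It is therefore enough to prove \eqref{key} in each of the following two cases.

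\emph{Case 1: $z\ne0$ on $[t',t)$.} On this interval,
\be\label{znorm}
\frac{d}{dt}\|z\|^{1-\gamma}=-(1-\gamma)K\mu'N^{1-\gamma}.
\ee
By \eqref{short}, we may assume that $\mu(t)-\mu(t'')=1$ for some $t''\in[t',t)$. We integrate \eqref{znorm} over $(t'',t)$ and use \eqref{short}:
\[
\|z(t'')\|^{1-\gamma}\ge(1-\gamma)K\int_{t''}^t\mu'N^{1-\gamma}\ge C^{-1}N(t)^{1-\gamma}.
\]
In other words, $z$ can survive only if the whole state is no larger than a multiple of its recent size. On the other hand $N\ge\|z\|$, so \eqref{znorm} also gives $\|z(t'')\|\le e^{-K(\mu(t'')-\mu(t'))}\|z(t')\|$. Together these inequalities yield \eqref{key} with $\sigma=K$.

\emph{Case 2: $z=0$ on $[t',t]$.} Here $N=\|w\|_3$, and we may assume that $w(t)\ne0$. By \eqref{grow}, $w$ does not vanish on $[t',t]$. So $a>0$, and we may take $s$ as a new time variable. This only reparametrizes the paths, and does not affect the inflow values. As a function of $s$, $w$ solves \eqref{lin} with $b=F(s)w$ and
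\[
U=\frac ua=y+\frac wa,\qquad \|U-y\|_3\le\frac1M\le\varepsilon .
\]
Since $ds/dt=a\ge\mu'$, estimate \eqref{key} follows from Proposition \ref{linstab}.

Taking $t'=0$ in \eqref{key}, we get $N(t)\le Ce^{-\sigma a_*t}N(0)$. Integrating \eqref{key} with respect to $t'$ and using $N\le\mu'$, we get
\[
tN(t)\le C\int_0^te^{-\sigma(\mu(t)-\mu(t'))}\mu'(t')\,dt'\le\frac C\sigma .
\]
In view of \eqref{decomp}, this proves \eqref{main}.

\subsection{Global existence}
Let $(u,s)$ be a maximal solution, defined on $[0,T)$, and assume that $T<\infty$. By \eqref{main}, $u$ is admissible on $[0,T]$, and $w$ solves \eqref{lin} on this interval. By Theorem \ref{thm1}, $w(t)$ has a limit in $X$ as $t\to T$. The functions $s$ and $z$ have bounded derivatives, so they have limits too. The local existence result then extends the solution beyond $T$, a contradiction. Theorem \ref{thm2} is proved. \qed

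\section{Application to flows without stagnation points}\label{sec6}

We finally consider the case where the sweeping flow can be taken stationary.

\begin{thm}\label{thm3}
Let $\theta\in C^\infty(\Ob)$ be harmonic, with $\partial_n\theta=0$ on $\Gamma\setminus\Sigma$ and $\nabla\theta\ne0$ on $\Ob$. There exist a constant gain $F$ and a number $M_0$ such that the following holds for all $M\ge M_0$, $K>0$, $\gamma\in(0,1)$ and $a_*\ge0$. Consider \eqref{euler} with the stationary feedback law
\begin{gather*}
u\cdot n=(a_*+M\|Pu\|_3)\,\partial_n\theta+z,\qquad \cT\curl u=FPu\ \text{ on the inflow set},\\
\frac{dz}{dt}=-K(a_*+N)N^{1-\gamma}\frac{z}{\|z\|^{1-\gamma}},\qquad N=\|Pu\|_3+\|z\| .
\end{gather*}
This system has a solution for every $u_0\in\mathcal V$. Every solution can be extended to $[0,+\infty)$ and satisfies
\[
\|u(t)-a_*\nabla\theta\|_3\le C\min\Big(e^{-\sigma a_*t}\,\|u_0-a_*\nabla\theta\|_3,\ \frac1t\Big),\qquad t>0,
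\]
with constants $C,\sigma>0$ independent of the solution.
\end{thm}

\begin{proof}
Along a trajectory of $y=\nabla\theta$ in $\Ob$, the bounded function $\theta$ increases at a rate at least $\min|\nabla\theta|^2>0$. Hence $y$ is a sweeping flow. By Proposition \ref{linstab}, $F$ can be taken constant, so the phase plays no role in \eqref{vars} and \eqref{law}. We conclude by the proof of Theorem \ref{thm2}, where the assumption on $\Sigma$ served only to provide a sweeping flow.
\end{proof}

The choice $\theta(x)=e\cdot x$ gives the following result. It applies to straight ducts of any cross section controlled at their two (rounded) ends, and to any domain when $\Sigma=\Gamma$.

\begin{Co}
Assume that a vector $e\ne0$ is tangent to $\Gamma$ at every point of $\Gamma\setminus\Sigma$. Then a stationary boundary feedback makes the rest state globally asymptotically stable in $\mathcal V$. For each $a_*>0$, a stationary boundary feedback makes the uniform flow $a_*e$ globally exponentially stable in $\mathcal V$.
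\end{Co}

\section*{Appendix: Proof of Proposition \ref{sweep}}

Let $\cH$ be the vector space of harmonic functions $\theta\in C^\infty(\Ob)$ with $\partial_n\theta\in C_0^\infty(\Sigma)$. We first show that the vectors $\nabla\theta(x)$, $\theta\in\cH$, span $\R^3$ if $x\in\Omega$, and that their tangential parts span the tangent plane if $x\in\Gamma$.

Let $e$ be a vector, tangent to $\Gamma$ if $x\in\Gamma$, such that the distribution $\nu:\theta\mapsto e\cdot\nabla\theta(x)$ vanishes on $\cH$. If $x\in\Omega$, let $G$ solve $-\Delta G=\nu$, $\partial_nG=0$. If $x\in\Gamma$, let $G$ solve $\Delta G=0$, $\partial_nG=\nu$. These problems are solvable because $\langle\nu,1\rangle=0$, and $G$ is smooth on $\Ob\setminus\{x\}$. By Green's formula, $\int_\Gamma Gh=0$ for all $h\in C_0^\infty(\Sigma\setminus\{x\})$ with zero mean. So $G$ is constant on $\Sigma\setminus\{x\}$, where its normal derivative vanishes. By unique continuation, $G$ is constant on $\Omega\setminus\{x\}$. If $x\in\Gamma$, this gives $\nu=0$. If $x\in\Omega$, then $\nu$ is the Laplacian of a distribution supported at $x$, and since $\nu$ is of order at most one, again $\nu=0$. Thus $e=0$.

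With a finite sequence $\theta_1,\dots,\theta_k$ in $\cH$ we associate the motion that follows $\nabla\theta_1,\dots,\nabla\theta_k$ successively, each during a unit time. Let $\mathcal N$ be the set of points of $\Ob$ that stay in $\Ob$ during all such motions. This set is closed and invariant under these motions. It does not meet $\Sigma$, because for $x\in\Sigma$ we can choose $\partial_n\theta_1(x)>0$.

We apply the inverse function theorem to the end point of the motion associated with $t_1\theta_1,t_2\theta_2,t_3\theta_3$, as a function of $(t_1,t_2,t_3)$. By the spanning property, $\mathcal N\cap\Omega$ is open. Since $\Omega$ is connected and $\mathcal N\ne\Ob$, we get $\mathcal N\subset\Gamma$. The motions starting from $\mathcal N$ therefore stay in $\Gamma$, and the same argument with two functions shows that $\mathcal N$ is open in $\Gamma$. So $\mathcal N$ is a union of components of $\Gamma$. Each component meets $\Sigma$, hence $\mathcal N$ is empty.

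By compactness, there are finitely many motions such that each point of $\Ob$ leaves $\Ob$ during one of them. We perform them one after the other, each being followed by its reverse. Let $\theta_1,\dots,\theta_k$ be the resulting sequence. A point staying in $\Ob$ throughout would be back at its initial position at the start of each of the chosen motions, so there is no such point. Finally, choose nonnegative functions $\kappa_i\in C_0^\infty((i-1)/k,\,i/k)$ with integral $1$, and extend $\theta(s,x)=\sum_i\kappa_i(s)\theta_i(x)$ periodically in $s$. Then $\nabla\theta$ is a sweeping flow, with $L=2$. \qed

\begin{thebibliography}{99}

\bibitem{AKM} S. N. Antontsev, A. V. Kazhikhov and V. N. Monakhov, \emph{Boundary Value Problems in Mechanics of Nonhomogeneous Fluids}, North-Holland, Amsterdam, 1990.

\bibitem{Bar} C. Bardos, Probl\`emes aux limites pour les \'equations aux d\'eriv\'ees partielles du premier ordre \`a coefficients r\'eels; th\'eor\`emes d'approximation; application \`a l'\'equation de transport, \emph{Ann. Sci. \'Ecole Norm. Sup.} 3 (1970), 185--233.

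\bibitem{BB} S. P. Bhat and D. S. Bernstein, Finite-time stability of continuous autonomous systems, \emph{SIAM J. Control Optim.} 38 (2000), 751--766.

\bibitem{BoBr} J. P. Bourguignon and H. Brezis, Remarks on the Euler equation, \emph{J. Funct. Anal.} 15 (1974), 341--363.

\bibitem{Boy} F. Boyer, Trace theorems and spatial continuity properties for the solutions of the transport equation, \emph{Differential Integral Equations} 18 (2005), 891--934.

\bibitem{CM} R. Coifman and Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires, \emph{Ann. Inst. Fourier} 28 (1978), 177--202.

\bibitem{C96} J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, \emph{J. Math. Pures Appl.} 75 (1996), 155--188.

\bibitem{C99} J.-M. Coron, On the null asymptotic stabilization of the two-dimensional incompressible Euler equations in a simply connected domain, \emph{SIAM J. Control Optim.} 37 (1999), 1874--1896.

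\bibitem{CN} J.-M. Coron and H.-M. Nguyen, Finite-time stabilization in optimal time of homogeneous quasilinear hyperbolic systems in one dimensional space, \emph{ESAIM Control Optim. Calc. Var.} 26 (2020), article 119.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, Fourier integral operators II, \emph{Acta Math.} 128 (1972), 183--269.

\bibitem{Eskin} G. I. Eskin, \emph{Boundary Value Problems for Elliptic Pseudodifferential Equations}, Amer. Math. Soc., Providence, 1981.

\bibitem{GKM} G.-M. Gie, J. P. Kelliher and A. L. Mazzucato, The 3D Euler equations with inflow, outflow and vorticity boundary conditions, arXiv:2203.15180.

\bibitem{G00} O. Glass, Exact boundary controllability of 3-D Euler equation, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000), 1--44.

\bibitem{G05} O. Glass, Asymptotic stabilizability by stationary feedback of the two-dimensional Euler equation: the multiconnected case, \emph{SIAM J. Control Optim.} 44 (2005), 1105--1147.

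\bibitem{GW} Y. Guo and Y. Wang, Stability of inflow problem for hyperbolic systems, arXiv:2604.17334.

\bibitem{Hen} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens, \emph{Proc. Amer. Math. Soc.} 118 (1993), 627--634.

\bibitem{Kom} V. Komornik, Rapid boundary stabilization of linear distributed systems, \emph{SIAM J. Control Optim.} 35 (1997), 1591--1613.

\bibitem{KOS} I. Kukavica, W. O\.za\'nski and M. Sammartino, The inviscid inflow-outflow problem via analyticity, arXiv:2310.20439.

\bibitem{KOX} I. Kukavica, W. O\.za\'nski and Q. Xu, Gevrey instability in the inviscid inflow-outflow problem, arXiv:2607.04604.

\bibitem{Ner} H. Nersisyan, Stabilization of the 2D incompressible Euler system in an infinite strip, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 30 (2013), 737--762.

\bibitem{PR} V. Perrollaz and L. Rosier, Finite-time stabilization of systems of conservation laws on networks, arXiv preprint, February 2013.

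\bibitem{See} R. T. Seeley, Complex powers of an elliptic operator, in \emph{Singular Integrals}, Proc. Sympos. Pure Math. 10, Amer. Math. Soc., 1967, 288--307.

\bibitem{Sle} M. Slemrod, A note on complete controllability and stabilizability for linear control systems in Hilbert space, \emph{SIAM J. Control} 12 (1974), 500--508.

\bibitem{Tri} R. Triggiani, On the stabilizability problem in Banach space, \emph{J. Math. Anal. Appl.} 52 (1975), 383--403.

\end{thebibliography}

\end{document}
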